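\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem~\ref{th:lower}}
\newtheorem*{mainB}{Theorem~\ref{th:factors}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\PF}{\mathcal{EG}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
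\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\I}[1]{\langle #1 \rangle}
\newcommand{\from}{\colon\thinspace}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Lower bounds on $\ell^{2}$--torsion]{Lower bounds on the $\ell^{2}$--torsion of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $\ell^{2}$--torsion $-\rho^{(2)}(\FF \rtimes_{\Phi} \ZZ)$ from below using a relative train-track representative for $\Phi$. Each exponentially growing stratum contributes at least a universal constant times the logarithm of its stretch factor, divided by a fixed power of the logarithm of its twisting. A logarithmic loss cannot be avoided. This is an analog of the lower bounds of Kin--Kojima--Takasawa and Liu on the volume of a fibered hyperbolic 3--manifold. For train-track maps with a suitable factorization into twists, we show that the $\ell^{2}$--torsion is comparable to the number of factors, whatever the exponents of the twists.
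\end{abstract}

\maketitle

\section{Introduction}

Let $\FF$ be a finitely generated non-abelian free group. An automorphism $\Phi \in \Aut(\FF)$ determines the \emph{free-by-cyclic group}
\[ G_{\phi} = \FF \rtimes_{\Phi} \ZZ = \I{\FF, t \mid t^{-1} x t = \Phi(x) \text{ for } x \in \FF}, \]
which depends only on the class $\phi \in \Out(\FF)$. Its $\ell^{2}$--torsion $-\rho^{(2)}(G_{\phi})$ serves as a volume. Indeed, if $M_{f}$ is the mapping torus of a pseudo-Anosov homeomorphism $f \from \Sigma \to \Sigma$, then $-\rho^{(2)}(\pi_{1}(M_{f})) = \vol(M_{f})/6\pi$ by L\"uck--Schick~\cite{LS}.

The relation between this volume and the stretch factor $\lambda(f)$ is well understood. Kojima--McShane~\cite{KM} proved that $\vol(M_{f}) \leq 3\pi\abs{\chi(\Sigma)} \log \lambda(f)$. Kin--Kojima--Takasawa~\cite{KKT} proved a reverse inequality whose constant depends on $\Sigma$ and on the systole of $M_{f}$. For closed $\Sigma$, Liu~\cite{Liu} showed that, with a universal constant $c > 0$:
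\begin{equation}\label{eq:liu}
\vol(M_{f}) \geq c \, \frac{\log \lambda(f)}{\log\bigl(3 + 1/\operatorname{sys}(M_{f})\bigr)}.
\end{equation}
The systole appears because a high power of a Dehn twist raises the stretch factor while adding only a bounded amount of volume. This is explained by the theorem of Brock~\cite{Brock} that volume is comparable to Weil--Petersson translation length.

For free-by-cyclic groups, Clay~\cite{Clay} proved an upper bound. If $f \from \Gamma \to \Gamma$ is a relative train-track map representing $\phi$, then:
\begin{equation}\label{eq:clay}
-\rho^{(2)}(G_{\phi}) \leq \sum_{s \in \PF(f)} n_{s} \log \lambda(f)_{s}.
\end{equation}
Here $\PF(f)$ indexes the exponentially growing strata, and the stratum $H_{s}$ has $n_{s}$ edges and Perron--Frobenius eigenvalue $\lambda(f)_{s}$. Clay asked for a lower bound analogous to that of Kin--Kojima--Takasawa. He later showed that a \emph{chain flare condition} forces the torsion to be non-zero~\cite{Clay2}. Robinson Arrieta~\cite{RA} has since shown that this condition fails on the rose for all atoroidal irreducible automorphisms.

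In this paper we give such a lower bound. In place of the systole we use the \emph{twisting} $\tw(f)_{s}$. This is the largest $m$ such that some reduced path $f^{k}(e)$, with $e$ an edge of $H_{s}$, contains the $m$th power of a closed path that crosses an edge of $H_{s}$. It is always finite (Corollary~\ref{co:finite}).

\begin{mainA}
There is a universal constant $c > 0$ such that for every relative train-track map $f \from \Gamma \to \Gamma$, representing $\phi \in \Out(\FF)$:
\[ -\rho^{(2)}(G_{\phi}) \geq c \sum_{s \in \PF(f)} \frac{\log \lambda(f)_{s}}{\log^{57}\bigl(2 + \tw(f)_{s}\bigr)}. \]
\end{mainA}

The constant does not depend on the rank, and $\phi$ is not assumed to be irreducible or atoroidal. The right-hand side is positive whenever $\PF(f) \neq \emptyset$, in agreement with a conjecture in~\cite{Clay}, but our concern is its size. The exponent $57$ has not been optimized. In view of \eqref{eq:liu} we expect the best exponent to be $1$. We do not prove this, although Example~\ref{ex:sharp} shows that no smaller exponent is possible.

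As $G_{\phi} \cong G_{\phi^{-1}}$, applying \cite[Corollary~1.1]{Clay} to both $\phi$ and $\phi^{-1}$ gives a two-sided estimate.

\begin{corollary}
Suppose $\phi \in \Out(\FF)$ is irreducible and $f$ is an irreducible train-track representative with $\lambda(\phi) > 1$. Then:
\[ \frac{c \log \lambda(\phi)}{\log^{57}(2 + \tw(f)_{1})} \leq -\rho^{(2)}(G_{\phi}) \leq 3\abs{\chi(\FF)} \log \min\{\lambda(\phi), \lambda(\phi^{-1})\}. \]
\end{corollary}

In particular, when the twisting is bounded, the ratio $\log \lambda(\phi)/\log \lambda(\phi^{-1})$ studied by Handel--Mosher~\cite{HM} is at most linear in the rank.

Our second result has no loss from twisting. It concerns the following maps.

\begin{definition}\label{def:bounded}
Let $f = f_{1} \circ \cdots \circ f_{N}$, where the $f_{i} \from \Gamma^{i} \to \Gamma^{i-1}$ are homotopy equivalences of graphs, indexed modulo $N$, that send edges to nontrivial edge-paths. The factorization is \emph{$B$--bounded} if:
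\begin{enumerate}
\item each $\Gamma^{i}$ has at most $B$ edges, and each $f_{i}(e)$ is a concatenation of at most $B$ \emph{syllables} $w^{m}$, where $w$ is a path with at most $B$ edges and $m \geq 1$ is arbitrary;
\item no cancellation occurs in any path $f_{i} \circ \cdots \circ f_{k}(e)$; and
\item each $f_{i+1} \circ \cdots \circ f_{i+B}$ maps every edge over every edge.
\end{enumerate}
\end{definition}

\begin{mainB}
For each $B$ there is a constant $C_{B}$ such that if $\phi \in \Out(\FF)$ has a representative with a $B$--bounded factorization into $N$ maps, then:
\[ N/C_{B} \leq -\rho^{(2)}(G_{\phi}) \leq C_{B} N. \]
\end{mainB}

Thus, as in Brock's theorem, each twist contributes a definite amount regardless of its exponent. In rank two this recovers the comparison between the volume of a punctured torus bundle and the number of syllables in its monodromy; see Gu\'eritaud--Futer~\cite{Gueritaud} for explicit constants.

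Both lower bounds come from a statement about a single path in a tree (Theorem~\ref{th:fox}): a definite proportion of the singular values of one of its Fox derivatives are large. We restrict the derivative to a submodule of small dimension and show that distant subpaths then give almost orthogonal vectors. This combines the partition trick of Powers~\cite{Powers} with a dimension count for an invariant percolation, using mass transport~\cite{BLPS}. We then reassemble the path one scale at a time, as in Ibragimov's variance estimate for weakly dependent sums~\cite{Ibragimov}. Long powers are kept whole until the scale reaches their length. This device is borrowed from the recompression of words~\cite{Jez,KRRW}. Highest powers were used to measure twisting in $\Out(\FF)$ by Alibegovi\'c~\cite{Alibegovic}. The use of Brown measure and of the work of Haagerup--Schultz~\cite{HS} for this problem is due to Clay~\cite{Clay2}.

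\medskip

Section~\ref{sec:paths} treats periodicity of paths and of train-track iterates. Section~\ref{sec:torsion} reduces lower bounds on $\ell^{2}$--torsion to lower bounds on singular values. The orthogonality estimates are proved in Section~\ref{sec:orth} and applied to Fox derivatives in Section~\ref{sec:fox}. Theorems~\ref{th:lower} and~\ref{th:factors} are proved in Section~\ref{sec:bounds}.

\section{Paths in trees and topological representatives}\label{sec:paths}

In this section we collect the combinatorial facts that we need.

\subsection{Periods}
Let $G$ be a countable group. A \emph{$G$--tree} is a countable simplicial tree with an action of $G$ that is free on unoriented edges. A \emph{path} in a tree is a nontrivial reduced edge-path $\sigma = e_{1} \cdots e_{L}$, and $\abs{\sigma} = L$. Given an oriented edge $e$, the \emph{Fox derivative} $\partial\sigma/\partial e \in \ZZ[G]$ is the sum of $\varepsilon g$ over the edges $ge^{\varepsilon}$ of $\sigma$, where $\varepsilon = \pm 1$.

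The \emph{period} $\per(\sigma)$ is the least $p \geq 1$ for which some $a \in G$ satisfies $ae_{i} = e_{i+p}$ for all $1 \leq i \leq L - p$. Thus $\per(\sigma) \leq \abs{\sigma}$, and passing to a subpath does not increase the period.

An \emph{axis} is a line $A$ along which some element of $G$ translates nontrivially. The translations of $A$ in $G$ form an infinite cyclic group. We write $\ell(A)$ for the translation length of a generator.

\begin{lemma}\label{lem:period}
\begin{enumerate}
\item If $\per(\sigma) < \abs{\sigma}$, then $\sigma$ lies in an axis $A$ with $\ell(A) \leq \per(\sigma)$.
\item Distinct axes $A$, $A'$ share at most $\ell(A) + \ell(A')$ edges.
\item A subpath of $A$ has period at most $\ell(A)$, with equality if its length exceeds $2\ell(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element sending $e_{i}$ to $e_{i+p}$ translates by $p$ along a line containing $e_{i} \cdots e_{i+p}$. This gives (1). For (2), choose generators $a$, $a'$ that translate in the same direction along the overlap. If the overlap is longer than stated, its first edge $e$ satisfies $aa'e = a'ae$. So $a$ and $a'$ commute and $A = A'$. Item (3) follows from (1) and (2).
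\end{proof}

A \emph{run} of a path $\gamma$ is an intersection $\gamma \cap A$ of length more than $2\ell(A)$. A \emph{core} is a path $[x, a^{m}x]$, where $a$ generates the translations of an axis $A$, $x$ is a vertex of $A$, and $m \geq 9$.

\subsection{Ladders}
The next definition lets us skip the scales at which a path consists essentially of long powers.

\begin{definition}\label{def:ladder}
A \emph{ladder of height $h$ and depth $D$} for a path $\gamma$ is a sequence of integers $1 = r_{0}, \ldots, r_{h}$, called \emph{rungs}, with $r_{p+1} \geq 2r_{p}$ and $r_{h} \leq \abs{\gamma} < 2r_{h}$, such that:
\begin{enumerate}
\item for each $p < h$, every vertex of $\gamma$ is within distance $r_{p}$ of a subpath of $\gamma$ with period at most $2r_{p}$ and length at least $r_{p+1}$; and
\item for each subpath $\sigma$ of $\gamma$, the interval $[\per(\sigma), \abs{\sigma}]$ contains at most $D$ rungs.
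\end{enumerate}
\end{definition}

Notice that (1) is automatic when $r_{p+1} = 2r_{p}$.

\subsection{Tiles}\label{sec:tiles}
A \emph{tile system} consists of $\FF$--trees $T_{0}, T_{1}, \ldots$, each with at most $n$ orbits of edges, together with equivariant substitutions assigning a path in $T_{i-1}$ to each edge of $T_{i}$. We require that repeated substitution turns each edge of $T_{k}$ into a reduced path in every $T_{i}$ with $i < k$. The resulting paths in $T_{0}$ are the \emph{$k$--tiles}. For $i \leq k$, each $k$--tile is subdivided into $i$--tiles. Let $\ell_{k}^{-}$ and $\ell_{k}^{+}$ be the least and greatest lengths of $k$--tiles.

Suppose $f \from \Gamma \to \Gamma$ is a relative train-track map and $s \in \PF(f)$. Choose a lift $\tilde f$ to $\widetilde{\Gamma}$ with $\tilde f(gx) = \Phi(g)\tilde f(x)$. Let $T_{0}$ be obtained from $\widetilde{\Gamma}$ by collapsing all edges that do not lie over $H_{s}$. Let $T_{i}$ be the same tree with the action twisted by $\Phi^{-i}$. No edges of $H_{s}$ cancel when $f^{k}(e)$ is reduced, for $e$ an edge of $H_{s}$~\cite[Lemma~5.8]{BH}. Hence $\tilde f$ induces a tile system.

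Write $n = n_{s}$ and $\lambda = \lambda(f)_{s}$. The lengths of the $k$--tiles are the row sums of the $k$th power of the transition matrix of $H_{s}$. Two entries of its Perron--Frobenius eigenvector differ by a factor of at most $\lambda^{n-1}$, and so:
\begin{equation}\label{eq:PF}
\lambda^{k-n+1} \leq \ell_{k}^{-} \leq \ell_{k}^{+} \leq \lambda^{k+n-1}.
\end{equation}
A subpath $\sigma$ of a tile with $\abs{\sigma} > m\per(\sigma)$ gives an $m$th power in $f^{k}(e)$. Conversely, an $m$th power crossing $H_{s}$ gives a subpath with $\abs{\sigma} \geq m\per(\sigma)$. Therefore, with the supremum taken over subpaths of tiles:
\begin{equation}\label{eq:tw}
\tw(f)_{s} \leq \sup \frac{\abs{\sigma}}{\per(\sigma)} \leq \tw(f)_{s} + 1.
\end{equation}

The following is a variant of Moss\'e's theorem on powers in substitutions~\cite{Mosse}.

\begin{lemma}\label{lem:runs}
In any tile system, suppose $\sigma$ is a subpath of a $k$--tile, $i \leq k$ and $\ell_{i}^{-} > 2n\per(\sigma)$. Then $\abs{\sigma} \leq (2n+2)\ell_{i}^{+}$.
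\end{lemma}

\begin{proof}
If not, $\sigma$ lies in an axis $A$ with $\ell(A) = \per(\sigma)$ and contains $2n+1$ consecutive $i$--tiles. These come from consecutive edges of a path in $T_{i}$, and some $g \in \FF$ sends one of these oriented edges to a later one. The translation length of $g$ on $T_{i}$ is between $1$ and $2n$. So $g$ is not an $m$th power for any $m > 2n$.

On the other hand, $g$ sends one tile in $A$ to a later one. By Lemma~\ref{lem:period}(2) we have $gA = A$. Thus $g$ translates $A$ by at least $\ell_{i}^{-} > 2n\ell(A)$, a contradiction.
\end{proof}

\begin{corollary}\label{co:finite}
For $s \in \PF(f)$ we have $\tw(f)_{s} \leq 8n_{s}^{2}\lambda(f)_{s}^{2n_{s}}$.
\end{corollary}

\begin{proof}
Given a subpath $\sigma$ of a $k$--tile, take the least $i$ with $\lambda^{i-n+1} > 2n\per(\sigma)$. Then $\abs{\sigma} \leq (2n+2)\lambda^{i+n-1}$, by Lemma~\ref{lem:runs} if $i \leq k$ and by \eqref{eq:PF} otherwise. This is at most $8n^{2}\lambda^{2n}\per(\sigma)$.
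\end{proof}

\section{\texorpdfstring{$\ell^{2}$}{l2}--torsion and singular values}\label{sec:torsion}

We refer to L\"uck's book~\cite{Luck} for Hilbert--$G$--modules, von Neumann dimension and the Fuglede--Kadison determinant $\det$.

\subsection{Singular values}
We identify a square matrix $X$ over $\CC[G]$ with the operator of right-multiplication by $X$ on $\ell^{2}(G)^{n}$. The trace is not normalized, so $\tr(I) = n$. For $\theta > 0$, let $d_{X}(\theta)$ be the trace of the spectral projection of $\abs{X}$ for $[\theta,\infty)$. Equivalently, it is the largest dimension of a Hilbert submodule on which $X$ multiplies all norms by at least $\theta$. This number is unchanged if we replace $X$ by $X^{*}$, multiply $X$ by a group element, or enlarge $G$. Also $d_{X} \geq d_{x}$ for each entry $x$ of $X$.

The \emph{Brown measure} $\mu_{X}$ is the compactly supported measure on $\CC$ of mass $n$ such that $\tr\log\abs{wI - X} = \int \log\abs{w - z} \, d\mu_{X}(z)$ for all $w \in \CC$.

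\begin{theorem}[Haagerup--Schultz~\cite{HS}]\label{th:HS}
The spectral distributions of $\abs{X^{k}}^{1/k}$ converge weakly to the image of $\mu_{X}$ under $z \mapsto \abs{z}$.
\end{theorem}

This is proved in \cite{HS} for $\mathrm{II}_{1}$ factors. We reach that setting by enlarging $G$ to $G * \ZZ * \ZZ$.

\begin{proposition}\label{prop:det}
Let $L = tX$, where $X$ is a square matrix over $\ZZ[\FF]$. Then $I - L$ is injective and:
\begin{equation}\label{eq:brown}
\log\det(I - L) = \int \log^{+}\abs{z} \, d\mu_{L}(z).
\end{equation}
If $d_{L^{k}}(\theta^{k}) \geq \epsilon$ for all large $k$, then $\log\det(I - L) \geq \epsilon\log\theta$.
\end{proposition}

\begin{proof}
For $\abs{\zeta} = 1$, consider the character of $G_{\phi}$ that is trivial on $\FF$ and sends $t$ to $\zeta$. Multiplication by this character is a unitary operator conjugating $L$ to $\zeta L$. Hence $\mu_{L}$ is rotation invariant. By Jensen's formula, $\tr\log\abs{I - L}$ equals the integral in \eqref{eq:brown}. As this is finite, $I - L$ is injective.

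Under the last hypothesis, Theorem~\ref{th:HS} shows that the closed set $\{\abs{z} \geq \theta\}$ has measure at least $\epsilon$.
\end{proof}

\subsection{The Jacobian}
Let $f$ be a relative train-track map with a lift $\tilde f$ as above, and choose a lift of each edge. The \emph{Jacobian} $J_{1}(f)$ is the matrix over $\ZZ[\FF]$ of the map induced by $\tilde f$ on $1$--chains. Its diagonal block for the stratum $H_{s}$ is $J_{1}(f)_{s}$, and we set $L_{f,s} = tJ_{1}(f)_{s}$. Up to unitary conjugacy, this operator does not depend on the choices.

The chain rule gives $(L_{f,s})^{k} = t^{k}J_{1}(f^{k})_{s}$. For $s \in \PF(f)$, the entries of $J_{1}(f^{k})_{s}$ are the Fox derivatives of the $k$--tiles, up to signs and multiplication by group elements.

\begin{theorem}[{Clay~\cite[Theorem~4.10]{Clay}}]\label{th:split}
If $f$ is a relative train-track map representing $\phi$, then:
\[ -\rho^{(2)}(G_{\phi}) = \sum_{s} \log\det(I - L_{f,s}). \]
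\end{theorem}

In \cite{Clay} it is assumed that the image of each vertex is fixed. This holds for some power $f^{p}$. Passing to $f^{p}$ multiplies the left-hand side by $p$~\cite[Theorem~7.27(4)]{Luck}, and it multiplies the right-hand side by $p$ by \eqref{eq:brown}. So the formula holds as stated.

\section{Almost orthogonality}\label{sec:orth}

In this section we associate a vector to each path and show that it is concentrated near the path.

\subsection{A submodule of small dimension}

\begin{convention}\label{con:small}
Let $T$ be a $G$--tree, let $e$ be an oriented edge with initial vertex $v$, and let $Q$ be a cyclic group of order $q \geq 2^{10}$. Set $\hG = G * Q$. Take a copy $gT$ of $T$ for each coset $gG$, and identify $gzv$ with $gv$ for all $g \in \hG$ and $z \in Q$. The result is a $\hG$--tree $\hT$ containing $T$. An element sending an edge of $T$ into $T$ belongs to $G$, so the periods of paths in $T$ are unchanged.

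Let $W \subset \ell^{2}(\hG)$ consist of the functions that are constant on each coset $gQ$. This is a Hilbert submodule of dimension $1/q$. Fix $\xi \in W$. For a path $\sigma$ in $\hT$, define $[\sigma] = [\sigma]_{\xi} \in \ell^{2}(\hG)$ by:
\[ [\sigma](g) = \sum_{xe^{\varepsilon} \text{ an edge of } \sigma} \varepsilon \, \xi(gx). \]
\end{convention}

Thus $[\sigma]$ is the image of $\xi$ under the adjoint of $\partial\sigma/\partial e$. It is additive under concatenation. Since $[x\sigma](g) = [\sigma](gx)$, inner products are unchanged when both paths are translated by the same element.

\begin{lemma}\label{lem:edges}
If $x, x' \in G$ are distinct, then $\abs{\I{[xe],[x'e]}} \leq 2q^{-1/2}\norm{\xi}^{2}$.
\end{lemma}

\begin{proof}
Let $Z \subset \hG$ be the set of elements whose normal form does not end in a nontrivial element of $Q$. It meets each coset $gQ$ once, so $\norm{1_{Z}\xi}^{2} = \norm{\xi}^{2}/q$. The inner product is $\sum_{g} \xi(g)\overline{\xi(gy)}$, where $y = x^{-1}x'$. For every $g$, either $g \in Z$ or $gy \in Z$. Now apply Cauchy--Schwarz.
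\end{proof}

\subsection{Localization}
For a set $Y$ of vertices of $\hT$, let $\Pi_{Y}$ be multiplication by the indicator function of $\{g \mid g^{-1}v \in Y\}$. Then $\norm{\Pi_{xY}[x\sigma]} = \norm{\Pi_{Y}[\sigma]}$. If $Y \cup Y'$ contains every vertex, then:
\begin{equation}\label{eq:cover}
\abs{\I{[\sigma],[\sigma']}} \leq \norm{\Pi_{Y}[\sigma]}\,\norm{[\sigma']} + \norm{[\sigma]}\,\norm{\Pi_{Y'}[\sigma']}.
\end{equation}
The \emph{shadow} $\calO(\mu)$ of a path $\mu$ is the set of vertices in the half-tree beyond its last edge. We say that $\mu$ \emph{leaves} a subtree if it starts in that subtree and shares no edge with it.

\begin{lemma}\label{lem:local}
Let $d \leq d'$ be positive integers and suppose $\abs{\sigma} \leq d'$. Suppose $\mu = \mu'\mu''$ leaves $\sigma$, where $\abs{\mu'} \geq d$ and $\per(\mu'') \geq d$. Then:
\[ \norm{\Pi_{\calO(\mu)}[\sigma]}^{2} \leq \frac{64}{q}\Bigl(\frac{d'}{d}\Bigr)^{2}\norm{[\sigma]}^{2}. \]
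\end{lemma}

\begin{proof}
Delete each edge of $\hT$ independently with probability $1/(2d')$. Denote the outcome by $\omega$ and call the remaining components \emph{clusters}. Let $U_{\omega}$ be the set of $g \in \hG$ such that no edge of $g\sigma$ is deleted. Divide $U_{\omega}$ into \emph{classes} according to the cluster containing $g\sigma$.

Define an operator $X_{\omega}$ on $\ell^{2}(\hG)$ by $X_{\omega}\xi' = 1_{U_{\omega}}[\sigma]_{\xi'}$ for $\xi' \in W$ and $X_{\omega} = 0$ on $W^{\perp}$. Let $V_{\omega}$ be the partial isometry in its polar decomposition. Then $P_{\omega} = V_{\omega}V_{\omega}^{*}$ is the projection onto the closure of the image of $X_{\omega}$, and $V_{\omega}^{*}V_{\omega}$ is at most the projection onto $W$. The matrix coefficients satisfy $V_{x\omega}(xg,xg') = V_{\omega}(g,g')$. As the law of $\omega$ is invariant, for each $g$ we have:
\begin{equation}\label{eq:mtp}
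\EE\, P_{\omega}(g,g) = \EE \sum_{x} \abs{V_{\omega}(1,x)}^{2} = \EE \sum_{x} \abs{V_{\omega}(x^{-1},1)}^{2} \leq \frac{1}{q}.
\end{equation}

For a cluster $\kappa$, multiplication by the indicator function of $\{g \mid gv \in \kappa\}$ preserves $W$. Applying it to $\xi'$ has the effect of restricting $X_{\omega}\xi'$ to the class of $\kappa$. So the restriction of $[\sigma]$ to any class is in the image of $P_{\omega}$. For $g \in U_{\omega}$, let $m_{\omega}(g)$ be the squared norm of the restriction of $[\sigma]$ to the class of $g$. Pairing this restriction with $P_{\omega}\delta_{g}$ gives:
\[ \abs{[\sigma](g)} \leq P_{\omega}(g,g)^{1/2}\, m_{\omega}(g)^{1/2}. \]
Let $\Omega_{g}$ be the event that $g \in U_{\omega}$ and one of the first $d$ edges of $g\mu$ is deleted. Its probability is at least $\frac{1}{2} \cdot \frac{d}{4d'}$. Integrating over $\Omega_{g}$ and using Cauchy--Schwarz and \eqref{eq:mtp}, we get:
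\[ \Bigl(\frac{d}{8d'}\Bigr)^{2}\abs{[\sigma](g)}^{2} \leq \frac{1}{q}\,\EE\bigl(1_{\Omega_{g}}m_{\omega}(g)\bigr). \]
Sum this over the $g$ with $v \in \calO(g\mu)$. It suffices to show that each class contains at most one such $g$ with $\omega \in \Omega_{g}$.

Suppose $g$ and $g'$ are two, with cluster $\kappa$, and write $\mu = e_{1} \cdots e_{L}$. Both $g\mu$ and $g'\mu$ start in $\kappa$, head towards $v$, and exit $\kappa$ within $d$ edges. All geodesics from $\kappa$ to $v$ exit $\kappa$ through the same edge and agree from there on. So there are $i, i' \leq d$ with $ge_{i+k} = g'e_{i'+k}$ for all $k \geq 0$ for which both sides are defined. If $i \neq i'$, then $\per(\mu'') \leq \abs{i - i'} < d$, which is false. Hence $i = i'$ and $g = g'$.
\end{proof}

\subsection{Cores}
For a core, there are estimates that do not depend on its length. In this subsection and in Section~\ref{sec:fox}, $C$ denotes a universal constant that may change from line to line.

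\begin{lemma}\label{lem:core}
Let $\nu$ be a core with axis $A$. Let $\ell = \ell(A)$ and let $\pr$ be the closest point projection to $A$.
\begin{enumerate}
\item Suppose $Y$ is the preimage under $\pr$ of $\ell$ consecutive vertices of $A$, all at distance at least $5\ell$ from $\nu$. Then $\norm{\Pi_{Y}[\nu]}^{2} \leq Cq^{-1/2}\norm{[\nu]}^{2}$.
\item Suppose $\mu = \mu'\mu''$ leaves $A$, where $\abs{\mu'} \geq d$ and $\per(\mu'') \geq d$. If $d' \geq \max\{d,\ell\}$, then $\norm{\Pi_{\calO(\mu)}[\nu]}^{2} \leq C(d'/d)q^{-1/2}\norm{[\nu]}^{2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the vertices of $A$ with $\ZZ$ so that $\nu$ runs from $0$ to $m\ell$. Let $a$ translate by $\ell$ and let $\sigma$ be the path from $0$ to $\ell$. Applying Lemma~\ref{lem:local} with $d = d' = \ell$ to the two segments of $A$ of length $4\ell$ next to $\sigma$ gives:
\begin{equation}\label{eq:tails}
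\norm{\Pi_{\{\pr \geq 5\ell\}}[\sigma]}, \ \norm{\Pi_{\{\pr \leq -4\ell\}}[\sigma]} \leq 8q^{-1/2}\norm{[\sigma]}.
\end{equation}
As $m \geq 9$, \eqref{eq:cover} gives $\abs{\I{[\sigma],[a^{m}\sigma]}} \leq \frac{1}{2}\norm{[\sigma]}^{2}$. Since $[\nu] - [a\nu] = [\sigma] - [a^{m}\sigma]$, it follows that $\norm{[\sigma]} \leq 2\norm{[\nu]}$.

In (2), put $Y = \calO(\mu)$. In both cases the sets $a^{k}Y$ are pairwise disjoint. Let $y_{k} = \norm{\Pi_{a^{k}Y}[\nu]}$. Then $y_{k-1} = \norm{\Pi_{a^{k}Y}[a\nu]}$, and so $\abs{y_{k} - y_{k-1}} \leq \norm{\Pi_{a^{k}Y}([\sigma] - [a^{m}\sigma])}$. Setting $Y^{+} = \bigcup_{k \geq 1} a^{k}Y$, we find:
\begin{equation}\label{eq:sobolev}
y_{0}^{2} = \sum_{k \geq 1} (y_{k-1}^{2} - y_{k}^{2}) \leq 2\norm{[\nu]}\bigl(\norm{\Pi_{Y^{+}}[\sigma]} + \norm{\Pi_{Y^{+}}[a^{m}\sigma]}\bigr).
\end{equation}

In (1), we may assume by symmetry that $\pr \geq (m+5)\ell$ on $Y$. Then \eqref{eq:tails} bounds both terms on the right.

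In (2), at most nine of the sets $a^{k}Y$, $k \in \ZZ$, project into $(-4\ell,5\ell)$. Each of these is the shadow of a path that leaves $\sigma$ and ends with $a^{k}\mu$, so Lemma~\ref{lem:local} applies to it. The union of the others is handled by \eqref{eq:tails}. The same holds for $a^{m}\sigma$. Thus both terms in \eqref{eq:sobolev} are at most $C(d'/d)q^{-1/2}\norm{[\sigma]}$.
\end{proof}

\section{Singular values of Fox derivatives}\label{sec:fox}

This section is devoted to the following theorem.

\begin{theorem}\label{th:fox}
There is a universal constant $K_{0}$ with the following property. Given an integer $D \geq 1$, let $K = K_{0}D^{4}$ and $q = K^{14}$. Suppose $\gamma$ is a path in a $G$--tree with at most $n$ orbits of edges, $\abs{\gamma} > q$, and $\gamma$ has a ladder of height $h$ and depth $D$. Then for some edge $e$:
\[ d_{\partial\gamma/\partial e}(\theta) \geq \frac{1}{q}, \quad \text{where } \theta^{2} = \frac{2^{h/(120D)}}{nq}. \]
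\end{theorem}

We take $K_{0}$ to be a large even integer. The constants $C$ below do not depend on it. Define $J$ by $K^{J} < \abs{\gamma} \leq K^{J+1}$.

\subsection{Shortening runs}
A \emph{$j$--run} is a run with period in $[K^{j},K^{j+1})$. We will often use the following consequence of Lemma~\ref{lem:period}.
\begin{itemize}
\item[$(*)$] A $j$--run shares at most $2K^{j+1}$ edges with any other $j$--run, and with any path of period less than $K^{j}$.
\end{itemize}

We define paths $\gamma = \gamma_{J}, \gamma_{J-1}, \ldots, \gamma_{0}$. To obtain $\gamma_{j}$ from $\gamma_{j+1}$, consider each $j$--run of length at least $10K^{j+3}$. Remove a core from its center, leaving a \emph{shortened run} whose length is between $8K^{j+3}$ and $9K^{j+3}$. Here removing a core means replacing $\alpha \cdot [x,a^{m}x] \cdot \alpha'$ by $\alpha \cdot a^{-m}\alpha'$, which is again reduced. By $(*)$, these operations do not interfere with each other. Each removed core has length at least $K^{j+3}$.

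The \emph{middle} of a shortened run is the part at distance at least $K^{j+3}$ from its ends. We recover $\gamma_{j+1}$ from $\gamma_{j}$ by inserting a core of the appropriate length at a vertex in each middle. Any choice of these vertices gives the same path.

\begin{lemma}\label{lem:short}
\begin{enumerate}
\item Each subpath of $\gamma_{j}$ of period less than $K^{j}$ is a translate of a subpath of $\gamma$.
\item If $p < h$ and $2r_{p} < K^{j}$, then $\gamma_{j}$ satisfies Definition~\ref{def:ladder}(1) for this $p$.
\item $\abs{\gamma_{j}} \geq \min\{\abs{\gamma}, 8K^{j+3}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use downward induction on $j$. For (1), $(*)$ lets us choose all insertion points outside the given subpath. For (2), choose them at distance at least $2K^{j+3}$ from the given vertex. In $\gamma_{j+1}$, a path of period less than $K^{j}$ that passes within $r_{p}$ of this vertex cannot reach an inserted core, again by $(*)$. So it is present in $\gamma_{j}$. Item (3) is clear.
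\end{proof}

Let $e$ be an edge whose orbit accounts for at least $\abs{\gamma_{0}}/n$ edges of $\gamma_{0}$. Adopt Convention~\ref{con:small} for this $e$ and $q$, and fix a unit vector $\xi \in W$. Since $\dim W = 1/q$, it suffices to prove that $\norm{[\gamma]} \geq \theta$. We call $\norm{[\sigma]}^{2}$ the \emph{energy} of $\sigma$.

\subsection{Partitions}
We construct a partition $\calP_{j}$ of $\gamma_{j}$ into subpaths, called \emph{blocks}. It will depend on $\xi$. The vertices between consecutive blocks are \emph{breakpoints}. We write $b_{j}$ for their number and $E_{j}$ for the sum of the energies of the blocks. The following properties will hold.

\begin{enumerate}
\item[(P1)] Each block $\beta$ of $\calP_{j}$ is of one of these types:
\begin{enumerate}
\item[(i)] $K^{j+2} \leq \abs{\beta} \leq 4K^{j+2}$;
\item[(ii)] $\beta$ is a core with $\per(\beta) < K^{j}$ and $\abs{\beta} > 4K^{j+1}$, whose run has length at most $\abs{\beta} + 9K^{j+2}$; or
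\item[(iii)] $\abs{\beta} \leq 4K^{j+2}$, and $\beta$ is adjacent to a block of type (ii) or is all of $\gamma_{j}$.
\end{enumerate}
\item[(P2)] Each subpath of $\gamma_{j}$ of period less than $K^{j}$ contains at most $20$ breakpoints.
\end{enumerate}

For $\calP_{0}$, take any partition into blocks of type (i). We now describe \emph{step $j$}, which builds $\calP_{j+1}$ from $\calP_{j}$.

Call a block of $\calP_{j}$ \emph{long} if its length exceeds $4K^{j+2}$. The endpoints of long blocks are \emph{forced}. A \emph{stretch} is a maximal concatenation of blocks that are not long. Parametrize a stretch by $[0,\Lambda]$. For each $i \geq 0$ with $(2i+3)K^{j+3} \leq \Lambda$, consider the window $[(2i+1)K^{j+3},(2i+2)K^{j+3}]$.

Set $M = 132$. For a breakpoint $x$, let $E(x)$ be the total energy of the $M$ blocks on each side of $x$. A window contains at least $K/4 - 2$ whole blocks. So we can choose one breakpoint $x$ in each window such that:
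\begin{equation}\label{eq:light}
\sum_{x \text{ chosen}} E(x) \leq \frac{C}{K}E_{j} \quad \text{and} \quad \#\{x \text{ chosen}\} \leq \frac{C}{K}b_{j}.
\end{equation}
The chosen points divide a stretch into pieces of length between $K^{j+3}$ and $4K^{j+3}$, unless the stretch has no window. In that case its length is less than $3K^{j+3}$.

By $(*)$, a block of type (ii) can meet a shortened run only within $2K^{j+1}$ of its ends. Hence the middle of each shortened run lies in one stretch and contains a chosen point, and the two blocks next to this point have type (i). Insert the removed core there. This gives a partition $\calQ_{j}$ of $\gamma_{j+1}$ into the inserted cores and the \emph{old blocks}, which are translates of the blocks of $\calP_{j}$.

Finally, $\calP_{j+1}$ is the coarsening of $\calQ_{j}$ that keeps only the forced and the chosen points. A chosen point at which a core was inserted gives two breakpoints. We regard the breakpoints of $\calP_{j+1}$ that are not forced as \emph{created} in step $j$. Each of them is at distance at least $K^{j+3}$ from all other breakpoints.

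\begin{lemma}
The partition $\calP_{j+1}$ satisfies {\rm (P1)} and {\rm (P2)}.
\end{lemma}

\begin{proof}
The pieces of stretches have type (i) or (iii), and the inserted cores have type (ii). By $(*)$, the run of a long block of $\calP_{j}$ contains no insertion point. So such a block still has type (ii).

Let $\sigma \subseteq \gamma_{j+1}$ have period less than $K^{j+1}$. Notice that a subpath containing three forced points contains a whole long block of $\calP_{j}$. So if $\abs{\sigma} \leq 4K^{j+2}$, then $\sigma$ contains at most three breakpoints.

Otherwise $\sigma$ lies in a run. If this is a $j$--run, it contains at most two forced points by $(*)$. It also contains at most twelve created points, because at most $10K^{j+3}$ of its edges lie outside an inserted core. If instead $\per(\sigma) < K^{j}$, then $\sigma$ is disjoint from the inserted cores by $(*)$, and we use (P2) for $\calP_{j}$.
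\end{proof}

\subsection{Energy}
Two distinct blocks of $\calP_{j}$ are \emph{near} if fewer than $M$ blocks lie between them.

\begin{lemma}\label{lem:orth}
Distinct members $\beta$, $\beta'$ of $\calQ_{j}$ satisfy
\begin{equation}\label{eq:orth}
\abs{\I{[\beta],[\beta']}} \leq CK^{-5/2}\norm{[\beta]}\,\norm{[\beta']},
\end{equation}
except possibly when:
\begin{enumerate}
\item[(a)] they are old blocks, near in $\calP_{j}$, with no inserted core between them; or
\item[(b)] one is an inserted core and the other is adjacent to it.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a path \emph{wide} if it is a concatenation of three paths of period at least $K^{j}$. Each of the three then has length at least $K^{j}$. We claim that if $\beta$ is an old block and $\mu$ is a wide path leaving $\beta$, then:
\begin{equation}\label{eq:leak}
\norm{\Pi_{\calO(\mu)}[\beta]}^{2} \leq CK^{-5}\norm{[\beta]}^{2}.
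\end{equation}
If $\beta$ is not long, use Lemma~\ref{lem:local} with $d = K^{j}$ and $d' = 4K^{j+2}$. If $\beta$ is long, it is a core of period less than $K^{j}$. Then $\mu$ exits its axis during the first of the three pieces, and we use Lemma~\ref{lem:core}(2) with $d = d' = K^{j}$. This proves the claim. Taking $d' = K^{j+1}$ shows that \eqref{eq:leak} also holds for an inserted core $\beta$, provided that the part of $\mu$ outside its axis is wide.

Suppose $\beta$ and $\beta'$ are old and (a) fails. Then the path between them contains $M = 6 \cdot 22$ consecutive blocks of $\calP_{j}$ or contains an inserted core. By (P2) or Lemma~\ref{lem:period}(3), it is a concatenation of two wide paths. Orient these away from $\beta$ and $\beta'$ respectively. Their shadows cover all vertices, so \eqref{eq:cover} and \eqref{eq:leak} give \eqref{eq:orth}.

Now suppose $\beta'$ is an inserted core with axis $A$, and (b) fails. The neighbors of $\beta'$ have type (i) and lie in $A$. So the projection of $\beta$ to $A$ is at distance at least $K^{j+2}$ from $\beta'$. By $(*)$, it has length at most $4K^{j+2}$. Let $Y$ be the preimage under $\pr$ of its $\frac{1}{2}K^{j+2}$--neighborhood in $A$. Then $Y$ is covered by $CK^{2}$ sets as in Lemma~\ref{lem:core}(1), and so:
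\[ \norm{\Pi_{Y}[\beta']}^{2} \leq CK^{2}q^{-1/2}\norm{[\beta']}^{2} = CK^{-5}\norm{[\beta']}^{2}. \]
The complement of $Y$ is the union of the shadows of two paths leaving $\beta$. Each ends with at least $\frac{1}{2}K^{j+2}$ edges of $A$ and hence is wide. If $\beta$ is an inserted core, its axis contains at most $2K^{j+1}$ of these edges, so the part outside its axis is also wide. In either case \eqref{eq:leak} applies, and we conclude using \eqref{eq:cover}.
\end{proof}

For a breakpoint $x$ of $\calP_{j}$, let $\Delta_{j}(x)$ be the sum of $\abs{\I{[\beta],[\beta']}}$ over the near pairs separated by $x$. Let $\Delta_{j} = \sum_{x} \Delta_{j}(x)$. Let $F_{j}$ be the sum of the energies of the members of $\calQ_{j}$, so that $F_{j} \geq E_{j}$.

\begin{lemma}\label{lem:step}
There is a universal constant $C_{1}$ such that, with $\delta = C_{1}K^{-1/2}$:
\begin{enumerate}
\item $E_{j+1} \geq (1 - \delta)F_{j} - 2\Delta_{j}$.
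\item There are numbers $\epsilon_{j}(x) \geq 0$, with sum at most $\delta F_{j}$, such that $\Delta_{j+1}(x) \leq \Delta_{j}(x) + \epsilon_{j}(x)$ if $x$ is forced and $\Delta_{j+1}(x) \leq \epsilon_{j}(x)$ if $x$ is created in step $j$.
\item $E_{0} \geq (1 - \delta)n_{e}$ and $\Delta_{0} \leq \delta n_{e}$, where $n_{e}$ is the number of edges of $\gamma_{0}$ in the orbit of $e^{\pm 1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P1), one of any three consecutive blocks of $\calP_{j}$ has length at least $K^{j+1}$. So a block of $\calP_{j+1}$ contains at most $CK^{2}$ members of $\calQ_{j}$. Expand $E_{j+1}$ and the $\Delta_{j+1}(x)$ in terms of these members. Each member is paired with at most $CK^{2}$ others, and each pair occurs for at most $M$ breakpoints. Hence the pairs satisfying \eqref{eq:orth} contribute at most $CK^{-1/2}F_{j}$ in total.

A pair as in Lemma~\ref{lem:orth}(a) has the same inner product as it had in $\calP_{j}$. These are the only other pairs that lie within one block of $\calP_{j+1}$. This proves (1).

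Pairs as in (a) contribute at most $\Delta_{j}(x)$ at a forced point $x$, and at most $M \cdot E(x)$ at a chosen point $x$. A pair as in (b) is separated only by an endpoint of the core $\nu$ inserted at a chosen point $x$. It contributes at most $\norm{[\nu]}E(x)^{1/2}$. By \eqref{eq:light} and Cauchy--Schwarz, the total at created points is at most $CK^{-1/2}F_{j}$. This proves (2).

For (3), expand in terms of single edges and use Lemma~\ref{lem:edges}.
\end{proof}

\subsection{Active steps}
Call step $j$, where $0 \leq j < J$, \emph{active} if $[K^{j-2},K^{j+3}]$ contains a rung. Steps $0$, $1$ and $2$ are active, since $r_{0} = 1$.

\begin{lemma}\label{lem:idle}
If step $j$ is not active, then $\gamma_{j+1} = \gamma_{j}$, $\calP_{j+1} = \calP_{j}$, and every breakpoint is forced.
\end{lemma}

\begin{proof}
As $r_{h} > \frac{1}{2}K^{J}$, there is a $p$ with $r_{p} < K^{j-2}$ and $r_{p+1} > K^{j+3}$. By Lemma~\ref{lem:short}(2), every vertex of $\gamma_{j-1}$ is within $K^{j-2}$ of a subpath $\sigma$ with $\per(\sigma) < K^{j-1}$ and $\abs{\sigma} > K^{j+3}$.

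Apply this at the center of a stretch of $\calP_{j-1}$. If the stretch had length at least $K^{j+2}$, then $\sigma$ would cover at least $\frac{1}{4}K^{j+2}$ of its edges. It would then contain more than $20$ breakpoints, contradicting (P2). So all stretches are shorter than $K^{j+2}$, and no points are chosen in step $j-1$.

Next apply it at the center of a long block $\beta$ of $\calP_{j-1}$. By Lemma~\ref{lem:period}, $\sigma$ lies in the axis of $\beta$. Then (P1) gives $\abs{\beta} > K^{j+3} - 9K^{j+1} > 4K^{j+2}$.

Thus $\calP_{j}$ consists of long blocks and of stretches that are single blocks shorter than $K^{j+2}$. So no points are chosen and no cores are inserted in step $j$, and every breakpoint is forced.
\end{proof}

\begin{lemma}\label{lem:life}
Suppose a breakpoint is created in step $j$ and is forced in steps $j+1, \ldots, j'$. Then at most $10D$ of the steps $j, \ldots, j'$ are active.
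\end{lemma}

\begin{proof}
We may assume $j' > j$. Every long block is a core that was inserted in an earlier step and has been long ever since. So the breakpoint is an endpoint of a core inserted in step $j$, with period less than $K^{j+1}$ and length more than $K^{j'+2}$. By Lemma~\ref{lem:short}(1), this core is a translate of a subpath of $\gamma$. Hence $[K^{j+1},K^{j'+2}]$ contains at most $D$ rungs. Each rung makes at most six steps active, so at most $6D$ of the steps $j+3, \ldots, j'-1$ are active.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fox}]
Let $D' = 10D$ and let $m$ be the number of active steps. By Lemma~\ref{lem:idle} we can ignore the other steps. Write $E^{(i)}$, $\Delta^{(i)}$ and $b^{(i)}$ for the values after the $i$th active step, and $F^{(i)}$ for the value of $F_{j}$ in that step. For $i = 0$, use $\calP_{0}$ and set $F^{(0)} = n_{e}$. Terms with negative index are zero.

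No breakpoint of $\calP_{0}$ is forced. So Lemma~\ref{lem:step}, Lemma~\ref{lem:life} and \eqref{eq:light} give:
\begin{equation}\label{eq:memory}
\Delta^{(i)} \leq \delta \sum_{l = i-D'+1}^{i} F^{(l)} \quad (i \geq 0), \qquad b^{(i)} \leq \frac{C}{K} \sum_{l = i-D'}^{i-1} b^{(l)} \quad (i \geq 1).
\end{equation}
Choose $K_{0}$ large enough that $10\delta D'^{2} \leq 1$ and $CD'/K \leq K^{-1/2}$. Then $\vartheta = 1 - 5\delta D'$ satisfies $\vartheta^{D'} \geq \frac{1}{2}$.

We claim that $E^{(i)} \geq \vartheta F^{(i)}$ for all $i$. For $i = 0$ this is Lemma~\ref{lem:step}(3). If it holds for all $l < i$, then $F^{(l+1)} \geq E^{(l)} \geq \vartheta F^{(l)}$ for these $l$. Hence $F^{(l)} \leq 2F^{(i)}$ for $i - D' \leq l < i$. Lemma~\ref{lem:step}(1) and \eqref{eq:memory} now give $E^{(i)} \geq (1 - \delta - 4\delta D')F^{(i)}$, which proves the claim.

As $\abs{\gamma} \leq K^{J+1}$, (P1) shows that $\calP_{J}$ has a single block. Therefore:
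\[ \norm{[\gamma]}^{2} = E^{(m)} \geq \vartheta^{m+1}n_{e} \geq 2^{-(m+1)/D'}\abs{\gamma_{0}}/n. \]

It remains to bound $\abs{\gamma_{0}}$ and $m$ from below. By \eqref{eq:memory} and induction, $b^{(i)} \leq K^{-i/(2D')}b^{(0)}$. If $j \leq J - 3$, then $\abs{\gamma_{j}} > 4K^{j+2}$ by Lemma~\ref{lem:short}(3). As the endpoints of a long block are breakpoints, $b_{j} \geq 1$ for such $j$. Thus $b^{(m-3)} \geq 1$ and $\abs{\gamma_{0}} \geq b^{(0)} \geq K^{(m-3)/(2D')}$.

Each rung lies in $[K^{j},K^{j+2}]$ for some $0 \leq j < J$, and this step $j$ is active. Such an interval contains at most $3\log_{2}K$ rungs, so $m \geq h/(3\log_{2}K)$. Since $K^{1/4} \geq 2$, we conclude:
\[ \norm{[\gamma]}^{2} \geq \frac{K^{m/(4D')}}{2nK} \geq \frac{2^{h/(120D)}}{nq}. \qedhere \]
\end{proof}

\section{Lower bounds on \texorpdfstring{$-\rho^{(2)}(G_{\phi})$}{the torsion}}\label{sec:bounds}

It remains to find ladders for tiles. For the first theorem, the powers of two suffice.

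\begin{theorem}\label{th:lower}
There is a universal constant $c > 0$ such that for every relative train-track map $f \from \Gamma \to \Gamma$, representing $\phi \in \Out(\FF)$:
\[ -\rho^{(2)}(G_{\phi}) \geq c \sum_{s \in \PF(f)} \frac{\log \lambda(f)_{s}}{\log^{57}\bigl(2 + \tw(f)_{s}\bigr)}. \]
\end{theorem}

\begin{proof}
Fix $s \in \PF(f)$. Let $D = 1 + \lfloor \log_{2}(1 + \tw(f)_{s}) \rfloor$ and $q = (K_{0}D^{4})^{14}$. Let $\gamma$ be a $k$--tile. By \eqref{eq:tw}, the powers of two up to $\abs{\gamma}$ form a ladder of depth $D$. By \eqref{eq:PF}, its height differs from $k\log_{2}\lambda(f)_{s}$ by an amount bounded independently of $k$.

Let $1 < \theta < \lambda(f)_{s}^{1/(240D)}$. For all large $k$, Theorem~\ref{th:fox} gives an entry $x$ of $(L_{f,s})^{k}$ with $d_{x}(\theta^{k}) \geq 1/q$. Applying Proposition~\ref{prop:det} and letting $\theta$ increase, we get:
\[ \log\det(I - L_{f,s}) \geq \frac{\log\lambda(f)_{s}}{240Dq} = \frac{\log\lambda(f)_{s}}{240K_{0}^{14}D^{57}}. \]
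By \eqref{eq:brown}, the remaining terms in Theorem~\ref{th:split} are non-negative. Summing over $s$ proves the theorem.
\end{proof}

\begin{theorem}\label{th:factors}
For each $B$ there is a constant $C_{B}$ such that if $\phi \in \Out(\FF)$ has a representative with a $B$--bounded factorization into $N$ maps, then:
\[ N/C_{B} \leq -\rho^{(2)}(G_{\phi}) \leq C_{B}N. \]
\end{theorem}

\begin{proof}
In this proof, $C$ depends only on $B$. The representative $f$ is an irreducible train-track map, so $-\rho^{(2)}(G_{\phi}) = \log\det(I - L)$, where $L = tJ_{1}(f)$.

We first prove the upper bound. Let $\norm{X}_{\log} = \tr\log(1 + \abs{X})$. Then $\log\det(I - L) \leq \norm{J_{1}(f)}_{\log}$. Moreover, both $\norm{XY}_{\log}$ and $\norm{X + Y}_{\log}$ are at most $\norm{X}_{\log} + \norm{Y}_{\log}$~\cite[Section~4]{FK}. The Jacobian is a product of $N$ matrices, which we pad with zeros to make square. Each factor is a sum of at most $B^{3}$ matrices with a single non-zero entry, of the form $\pm(1 + x + \cdots + x^{m-1})g$ with $x$ of infinite order. Such a matrix $X$ has $\norm{X}_{\log} \leq \int_{0}^{1} \log(1 + 2/\abs{1 - e^{2\pi iu}}) \, du < \infty$. The upper bound follows.

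For the lower bound, consider the tile system given by the universal covers of the $\Gamma^{i}$ and lifts of the $f_{i}$. The sequence $\ell_{i}^{-}$ is non-decreasing. Each graph has at least two edges, so Definition~\ref{def:bounded}(3) gives:
\begin{equation}\label{eq:mix}
\ell_{i+B}^{-} \geq \max\{\ell_{i}^{+}, 2\ell_{i}^{-}\}.
\end{equation}
For $u \geq 1$, let $\iota(u)$ be the largest $i$ with $\ell_{i}^{-} \leq u$. By \eqref{eq:mix} and Lemma~\ref{lem:runs}, for every $u \geq 1$ and every subpath $\sigma$ of a tile:
\begin{equation}\label{eq:iota}
\iota(2u) \leq \iota(u) + B \quad \text{and} \quad \iota(\abs{\sigma}) \leq \iota(\per(\sigma)) + C.
\end{equation}

Let $\gamma$ be a $k$--tile and set $r_{0} = 1$. As long as $2r_{p} \leq \abs{\gamma}$, let $r_{p+1}$ be the largest integer for which Definition~\ref{def:ladder}(1) holds. Then $r_{p+1} \geq 2r_{p}$. By \eqref{eq:iota} we have $\iota(r_{p+1}) \leq \iota(r_{p}) + C$. Since $\iota(\abs{\gamma}) \geq k$, the height is at least $k/C - C$. We will show that at most $C$ rungs have any given value of $\iota$. By \eqref{eq:iota}, the ladder then has depth at most $C$.

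Decompose $\gamma$ recursively into subpaths, called \emph{nodes}. For $i \geq 1$, an $i$--tile splits into the images of at most $B$ syllables. The image of a syllable $w^{m}$ splits into $m$ translates of the image of $w$. Each of these splits into at most $B$ $(i-1)$--tiles. We say that the $i$--tile, its syllables and these translates have \emph{index} $i$. The nodes of index $i$ have at most $3B^{2}$ different lengths, all in $[\ell_{i-1}^{-},\ell_{i+B}^{-}]$. So at most $C$ node lengths have any given value of $\iota$. It therefore suffices to show that $[u,u')$ contains at most $C$ rungs whenever $u < u'$ are consecutive node lengths. This is clear if $u' \leq Bu$, so assume $u' > Bu$.

Call a node \emph{big} if its length is at least $u'$, and \emph{small} otherwise. A big syllable with small children has period at most $u$; call it \emph{good}. Every other big node has a big child and at most $B$ small children. A big node with a small child has index in $(\iota(u) - B, \iota(u) + 2]$.

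Given a vertex $x$ of $\gamma$, start at $\gamma$ and pass repeatedly to the big child closest to $x$, until a good node is reached. The distance to $x$ increases only at nodes with a small child, and then by at most $Bu$. There are at most $3(B+2)$ such nodes along the way. So $x$ is within $3B(B+2)u$ of a good node. Consequently, if $r_{p} \geq 3B(B+2)u$ is not the last rung, then $r_{p+1} \geq u'$. This proves the bound on the depth.

The entries of $J_{1}(f^{k})$ are Fox derivatives of $kN$--tiles. Theorem~\ref{th:fox} now gives $d_{L^{k}}(2^{kN/C}) \geq 1/C$ for all large $k$. The lower bound follows from Proposition~\ref{prop:det}.
\end{proof}

\begin{example}\label{ex:sharp}
Let $x_{1}, \ldots, x_{n}$ be a basis of $\FF$, indexed modulo $n$, and let $N$ be a multiple of $n$. Given positive integers $m_{1}, \ldots, m_{N}$, let $f_{i}$ be the map of the rose that sends $x_{i}$ to $x_{i}x_{i+1}^{m_{i}}$ and fixes the other petals. The transition matrix of any $n$ consecutive factors dominates the sum of the identity and a cyclic permutation matrix. So the factorization is $n^{2}$--bounded, and $-\rho^{(2)}(G_{\phi})$ is comparable to $N$ with constants depending only on $n$.

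Now take $N = n$ and $m_{i} = m$ for all $i$. As $m \to \infty$, the torsion stays bounded while $\lambda(\phi) \geq m$. By Corollary~\ref{co:finite}, $\log(2 + \tw(f)_{1})$ is at most a constant multiple of $\log\lambda(\phi)$. Hence the exponent in Theorem~\ref{th:lower} cannot be replaced by any number less than $1$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Alibegovic} E.~Alibegovi\'c, Translation lengths in $\Out(F_{n})$, \emph{Geom. Dedicata} 92 (2002).

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, Group-invariant percolation on graphs, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{BH} M.~Bestvina and M.~Handel, Train tracks and automorphisms of free groups, \emph{Ann. of Math.} 135 (1992).

\bibitem{Brock} J.~Brock, Weil--Petersson translation distance and volumes of mapping tori, \emph{Comm. Anal. Geom.} 11 (2003).

\bibitem{Clay} M.~Clay, $\ell^{2}$--torsion of free-by-cyclic groups, \emph{Q. J. Math.} 68 (2017); arXiv:1509.09258.

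\bibitem{Clay2} M.~Clay, Chain flaring and $L^{2}$--torsion of free-by-cyclic groups, arXiv:2107.09775.

\bibitem{FK} T.~Fack and H.~Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} 123 (1986).

\bibitem{Gueritaud} F.~Gu\'eritaud, On canonical triangulations of once-punctured torus bundles and two-bridge link complements, with an appendix by D.~Futer, \emph{Geom. Topol.} 10 (2006).

\bibitem{HS} U.~Haagerup and H.~Schultz, Invariant subspaces for operators in a general $\mathrm{II}_{1}$-factor, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 109 (2009).

\bibitem{HM} M.~Handel and L.~Mosher, The expansion factors of an outer automorphism and its inverse, \emph{Trans. Amer.\ Math. Soc.} 359 (2007).

\bibitem{Ibragimov} I.~A.~Ibragimov, A note on the central limit theorem for dependent random variables, \emph{Theory Probab. Appl.} 20 (1975).

\bibitem{Jez} A.~Je\.z, Recompression: a simple and powerful technique for word equations, \emph{J. ACM} 63 (2016).

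\bibitem{KKT} E.~Kin, S.~Kojima and M.~Takasawa, Entropy versus volume for pseudo-Anosovs, \emph{Experiment. Math.} 18 (2009).

\bibitem{KRRW} T.~Kociumaka, J.~Radoszewski, W.~Rytter and T.~Wale\'n, Internal pattern matching queries in a text and applications, \emph{SIAM J. Comput.} 53 (2024).

\bibitem{KM} S.~Kojima and G.~McShane, Normalized entropy versus volume for pseudo-Anosovs, \emph{Geom. Topol.} 22 (2018).

\bibitem{Liu} Y.~Liu, Entropy versus volume via Heegaard diagrams, arXiv:2312.14255.

\bibitem{Luck} W.~L\"uck, \emph{$L^{2}$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{LS} W.~L\"uck and T.~Schick, $L^{2}$-torsion of hyperbolic manifolds of finite volume, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{Mosse} B.~Moss\'e, Puissances de mots et reconnaissabilit\'e des points fixes d'une substitution, \emph{Theoret. Comput. Sci.} 99 (1992).

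\bibitem{Powers} R.~T.~Powers, Simplicity of the $C^{*}$-algebra associated with the free group on two generators, \emph{Duke Math. J.} 42 (1975).

\bibitem{RA} J.~A.~Robinson Arrieta, Chain flaring fails on the rose for atoroidal irreducible automorphisms, arXiv:2610.34571.

\end{thebibliography}

\end{document}
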